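\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, fullpage}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Ar}{\operatorname{Ar}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\dlog}{d\log}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{eg}[thm]{Example}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\title{Twistor diagrams and the Correlahedron}
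\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The correlahedron is the space of $N$ lines in real twistor space whose mutual brackets are all positive. Eden, Heslop and Mason conjectured that it determines the planar correlator of stress-tensor multiplets in $\mathcal N=4$ super Yang--Mills theory. We prove this in maximal Grassmann degree for every $N$, which is the case of the four-point integrand at every loop order. Precisely, the correlahedron modulo conformal transformations has a canonical form, and this form is the sum of the planar twistor (MHV) diagrams. The proof reads a diagram as a plane framework of bars, and positivity as an expansive motion. On a facet, each planar graph then contributes the canonical form of a sum of cells indexed by pseudo-triangulations. It follows that the integrand is a sum of $\dlog$ forms and that all its leading singularities are integers.
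\end{abstract}

\maketitle

\tableofcontents

The amplituhedron \cite{AT} presents the planar amplitudes of $\mathcal N=4$ super Yang--Mills theory (SYM) as canonical forms of regions defined by positivity. Its cells usually come from BCFW recursion, and these cells are now known to tile it \cite{ELT,Gal}. The theory has a second expansion, into MHV diagrams, which are Feynman diagrams in twistor space. Agarwala and Marin Amat \cite{AM} attached positroids to these diagrams. Their aim was to use the diagrams to understand both the amplituhedron and an extension of it to correlation functions. This programme met an obstacle. Beyond NMHV, one cannot assign a cell to each diagram so that the spurious boundaries match \cite{HS}; see also \cite{AMc}.

For correlation functions, the twistor diagrams of \cite{CDE} give a formula at all orders. The central object is a symmetric rational function $f_N$ of $N$ points in spacetime \cite{EHKS}. It is the integrand of the correlator of four stress-tensor multiplets at $N-4$ loops. Its light-like limits give the squares of amplitudes with any number of legs and loops \cite{ABMS,EHM}. It has been computed through twelve loops \cite{BHST}.

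Eden, Heslop and Mason \cite{EHM} proposed a geometry for correlators, the correlahedron, in each Grassmann degree $k\le N-4$. In the maximal degree $k=N-4$, where the correlator is $f_N$, it has a simple description. A point of spacetime is a line in $\bP^3$, and the squared distance $D_{ij}$ between two points is the determinant of the two lines. The correlahedron is the set of configurations of real lines with all $D_{ij}>0$. The conjecture is that the form with logarithmic singularities on its boundary is given by $f_N$. One example is worked out in \cite{EHM}. Dian and Heslop \cite{DH} studied the light-like boundaries, and proved many cases of the corresponding statement for squared amplitudes. The strongest evidence so far is due to He, Huang and Kuo \cite{HHK1,HHK2}, who recovered the integrand through four loops from a closely related geometry fibred over the first four points.

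In this paper we prove the conjecture in maximal degree for all $N$. Theorem \ref{mainthm} states that the correlahedron, modulo the conformal group, has the canonical form
\[
\Omega_N=f_N\,\frac{d^4x_1\cdots d^4x_N}{\operatorname{vol}PGL_4}.
\]
The conjecture of \cite{EHM} does not come with a precise definition of this form. We use a strong one: a canonical form is a sum of $\dlog$ forms that is Poincar\'e dual to the region, Definition \ref{canonicaldfn}. This implies that every iterated residue of $\Omega_N$, on any birational model, is the canonical form of the corresponding boundary. In particular, all leading singularities of $f_N$ are integers, Corollary \ref{residuecor}. We do not treat lower Grassmann degree, except to show that the conjecture cannot hold for $k=0$, Remark \ref{degreezero}.

The proof rests on a change of language. After projecting from the reference twistor, a line becomes a point of the plane with a velocity, and $D_{ij}$ measures how fast two points move apart. The matrix of a twistor diagram becomes the rigidity matrix of its graph, and the correlahedron becomes a family of cones of expansive motions. Rote, Santos and Streinu \cite{RSS} described these cones using pseudo-triangulations, and Haas et al.\ \cite{Haas} determined which graphs occur. We show that on a facet each planar graph contributes several cells, one for each way of drawing it as a pseudo-triangulation, and that their forms add up to its Feynman rule, Theorem \ref{diagramthm}. This is consistent with \cite{HS}, because we allow several cells for one diagram and discard regions whose canonical form is zero. The linearity of $D_{ij}$ in half of the variables was exploited in \cite{AT2}, and pseudo-triangulations also appear in Galashin's work on the loop amplituhedron \cite{Gal}.

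The paper has four sections. Section \ref{diagrams} defines $f_N$ by its Feynman rules and gives a formula for its residues, Theorem \ref{residuethm}. Section \ref{language} collects what we need about canonical forms and pseudo-triangulations. Section \ref{geometry} computes the canonical form of a facet, Theorem \ref{facetthm}, and deduces the main theorem. Section \ref{future} lists some open questions.

\section{Twistor diagrams and correlators}\label{diagrams}

We take the Feynman rules of \cite{CDE}, as recalled in \cite[Section 4.1]{EHM}, as the definition of the correlator. No other physical input is used in the proofs.

\subsection{The Feynman rules of correlators}

Fix $N\ge5$ lines $X_i=Z_{i1}\wedge Z_{i2}$, with $Z_{i\alpha}\in\C^4$, and a reference twistor $Z_*\in\C^4$. Write
\[
D_{ij}=\det(Z_{i1},Z_{i2},Z_{j1},Z_{j2}).
\]
A function has \emph{weight} $m$ in $X_i$ if changing the frame $(Z_{i1},Z_{i2})$ by $g\in GL_2$ multiplies it by $(\det g)^m$.

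\begin{dfn}
A \emph{spherical graph} is a connected simple graph with a cyclic order of the edges at each vertex, such that these orders embed it in the oriented sphere. Different cyclic orders give different spherical graphs. An \emph{angle} $(i;j,k)$ is a pair of edges $ij,ik$ such that $ik$ follows $ij$ at $i$. A vertex of degree two has two angles. A \emph{twistor diagram} is a spherical graph on $\{1,\dots,N\}$ with $2N-4$ edges and all degrees at least two.
\end{dfn}

A \emph{relation} is a vector $c\in\C^{2N+1}$ with $c_*Z_*+\sum c_{i\alpha}Z_{i\alpha}=0$. It has one column labelled $*$ and two columns for each vertex. For a set $I$ of five columns, let $c_I$ be the relation supported on $I$ given by Cramer's rule. When $I$ consists of $*$ and the columns of $i$ and $j$, we write $I=ij$, and choose the sign so that the $*$ entry of $c_{ij}$ is $D_{ij}$. Let $\sigma_{ij}\in\C^2$ be the entries of $c_{ij}$ in the columns of $i$, and put $[ijk]=\det(\sigma_{ij},\sigma_{ik})$.

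\begin{dfn}
For a spherical graph $G$, let
\[
w(G)=\prod_{\text{edges }e}\frac1{D_e}\prod_{\text{angles }(i;j,k)}\frac1{[ijk]}.
\]
For a twistor diagram $G$, let $\cM(G)$ be the $(2N-4)\times(2N+1)$ matrix whose rows are the $c_e$ for $e\in G$. Let $\Delta_G(I)$ be the minor obtained by deleting the five columns in $I$.
\end{dfn}

The Feynman rules assign to $G$ the function $w(G)$ times one fermionic delta function for each row of $\cM(G)$. The components of this expression are $w(G)$ times a product of four minors, one for each supersymmetry.

\begin{dfn}\label{fdfn}
The function $f_N$ is defined by the sum over twistor diagrams
\begin{equation}\label{feq}
2(-1)^N D_{12}^2D_{34}^2\,f_N=\sum_G w(G)\,\Delta_G(12)^2\Delta_G(34)^2 .
\end{equation}
\end{dfn}

The right side is the planar correlator with $\operatorname{tr}\phi^2$ at the points $1,2$, with $\operatorname{tr}\bar\phi^2$ at the points $3,4$, and with Lagrangians at the other points. So $f_N$ is the function $f^{(N-4)}$ of \cite{EHKS}. Example \ref{lowloops} confirms the normalization.

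The function $f_N$ is $SL_4$ invariant and has weight $-4$ in each line. Indeed, if $i$ has degree $d$ in $G$, then $w(G)$ has weight $-4d$ in $X_i$. The minor $\Delta_G(jk)$ has weight $d$ if $i\in\{j,k\}$, and $d-1$ otherwise.

\subsection{Diagrams as frameworks}

We mostly work in the chart
\begin{equation}\label{chart}
Z_*=(0,0,0,1),\qquad Z_{i1}=(1,0,a_i,-v_i^2),\qquad Z_{i2}=(0,1,b_i,v_i^1).
\end{equation}
Think of $p_i=(a_i,b_i)$ as a point in the plane and of $v_i=(v_i^1,v_i^2)$ as its velocity. Then
\[
D_{ij}=(p_i-p_j)\cdot(v_i-v_j),\qquad \sigma_{ij}=(b_i-b_j,\ a_j-a_i),\qquad [ijk]=\det(p_j-p_i,\ p_k-p_i).
\]
Up to a quarter turn in each pair of columns, $\cM(G)$ without its $*$ column is the matrix of the linear map $v\mapsto(D_e)_{e\in G}$. This is the rigidity matrix of $G$. Every $D_{ij}$ vanishes on the three \emph{trivial motions} $\theta_1,\theta_2,\theta_3$, given by $v_i=(1,0)$, $v_i=(0,1)$ and $v_i=(-b_i,a_i)$.

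\begin{dfn}
Let $H$ be a graph with $n$ vertices and $2n-3$ edges. Its \emph{rigidity determinant} $J_H(p)$ is the determinant of $v\mapsto(D_e)_{e\in H}$ on velocities modulo trivial motions. It is defined up to sign by
\begin{equation}\label{pin}
\det\big((D_e)_{e\in H},\ell_1,\ell_2,\ell_3\big)=\pm J_H\det\big(\ell_r(\theta_s)\big)
\end{equation}
for any three linear forms $\ell_r$ in the velocities. The graph $H$ is \emph{Laman} if every $m\ge2$ of its vertices span at most $2m-3$ edges.
\end{dfn}

The polynomial $J_H$ is the pure condition of White and Whiteley \cite{WW}. It vanishes unless $H$ is Laman. A Laman graph with at least three vertices is $2$-connected, so the faces of a spherical Laman graph are simple cycles.

\subsection{The spurious poles}

The cancellation of the poles $[ijk]=0$ is due to \cite{CDE}, and the permutation symmetry of $f_N$ to \cite{EHKS}. We include proofs, in order to depend only on Definition \ref{fdfn}.

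Call four sets $I_1,\dots,I_4$ of five columns \emph{admissible} if each vertex has a column in at most two of them. Put
\[
\Phi(I_1,\dots,I_4)=\sum_Gw(G)\prod_{r=1}^4\Delta_G(I_r).
\]

\begin{lem}\label{spurious}
If $I_1,\dots,I_4$ are admissible, then $\Phi(I_1,\dots,I_4)$ does not depend on $Z_*$. It vanishes unless every $I_r$ contains $*$.
\end{lem}

\begin{proof}
Each of the $2(2N-4)$ brackets in $w(G)$ is quadratic in $Z_*$. The minor $\Delta_G(I)$ has degree $2N-4$ if $*\in I$, and $2N-5$ otherwise. So $\Phi$ is homogeneous in $Z_*$, of degree minus the number of $I_r$ that omit $*$. Both claims follow if $\Phi$ has no pole along $q=[ijk]=0$. We may check this in the chart \eqref{chart}, since a change of frames only forms linear combinations of admissible $\Phi$.

On $q=0$ write $p_m=p_0+t_mu$ for $m=i,j,k$. Put $t_{ij}=t_i-t_j$ and $y_m=u\cdot v_m$. Let $\xi_m$ be the vector with $y_m$ in the column $*$ and $(u^2,-u^1)$ in the columns of $m$. Then
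\begin{equation}\label{collinear}
c_{ij}=t_{ij}(\xi_i-\xi_j),\qquad D_{ij}=t_{ij}(y_i-y_j).
\end{equation}
A diagram with a factor $1/q$ contains two or three sides of the triangle $ijk$.

Suppose it contains all three. The three rows are dependent on $q=0$, so the product of minors is divisible by $q^4$. Each of $i,j,k$ contributes at most one factor $1/q$, or two if its degree is two. They cannot all have degree two. So there is a pole only if two of them, say $i$ and $j$, have degree two, and $ki,kj$ are consecutive at $k$. The pole is then simple. Exchanging these two edges at $k$ gives another diagram. Its residue is opposite, because $\sigma_{ki}$ and $\sigma_{kj}$ are parallel on $q=0$.

Suppose it contains just two sides, forming an angle $(i;j,k)$. If $i$ has degree two, then at least two of the minors keep both columns of $i$. Each of these is divisible by $q$, and there is no pole. Otherwise the pole is simple. Replace the two edges by a new vertex joined to $i,j,k$ in this cyclic order. The result is a spherical graph in which $i,j,k$ have degree at least two. Contracting one of the three new edges gives a diagram with the angle $(i;j,k)$, $(j;k,i)$ or $(k;i,j)$. This groups the remaining poles in triples.

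Consider the first diagram of a triple. By \eqref{collinear}, each minor is $t_{ij}t_{ik}$ times a factor common to the triple. The six other angles that contain the edge $ij$ or $ik$ contribute $t_{ij}^3t_{ik}^3$ to the denominator, again up to a common factor. Together with $D_{ij}D_{ik}$, this shows that the residue is a common factor times $1/\big((y_i-y_j)(y_i-y_k)\big)$. The three cyclic images of this fraction add up to zero.
\end{proof}

\begin{thm}\label{symmetric}
The function $f_N$ is independent of $Z_*$ and symmetric in the $N$ lines. Its only poles are along the divisors $D_{ij}=0$, and they are at most simple.
\end{thm}

\begin{proof}
Independence of $Z_*$ is Lemma \ref{spurious}. The relations form a space of dimension $2N-3$, whose Pl\"ucker coordinates are, up to sign, the complementary $4\times4$ determinants of the twistors. If we append a relation $c$ to $\cM(G)$, we obtain a multiple $m_G(c)$ of this Pl\"ucker vector, and $m_G$ is linear. Comparing the coordinate that uses one column of $I$ and all columns outside $I$ gives $m_G(c_I)=\pm\Delta_G(I)$, with a sign independent of $G$. So $\Phi$ extends to a multilinear form $\sum_Gw(G)\prod_rm_G(c^r)$ on relations.

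Put $\hat c_{ij}=c_{ij}/D_{ij}$, and let $i,j,k,l,m$ be distinct. The relation $\hat c_{kl}-\hat c_{km}$ is supported on the columns of $k,l,m$. So it is a combination of relations $c_I$ with $I$ inside these six columns. By Lemma \ref{spurious},
\[
\Phi(\hat c_{ij},\hat c_{ij},\hat c_{kl},\hat c_{kl})=\Phi(\hat c_{ij},\hat c_{ij},\hat c_{km},\hat c_{kl})=\Phi(\hat c_{ij},\hat c_{ij},\hat c_{km},\hat c_{km}).
\]
Thus \eqref{feq} holds with any four distinct labels in place of $1,2,3,4$, and $f_N$ is symmetric.

If at most one pair of lines meets, then a general $Z_*$ makes all brackets nonzero. So the only poles are the $D_{ij}$. To see that $D_{ij}$ is at most a simple pole, use \eqref{feq} with two pairs other than $ij$.
\end{proof}

\subsection{The physical poles}

By symmetry it is enough to study the pole $D_{12}=0$. We move the common point of $X_1$ and $X_2$ to $Z_*$. A line $X$ through $Z_*$ lies outside the chart \eqref{chart}. It is described by the affine function $L$ on the plane such that the determinant of $X$ and $X_i$ is $L(p_i)$. We write $L(i)$ for $L(p_i)$.

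\begin{dfn}
Let $\phi$ be a closed polygon, and let $i^-,i^+$ be the neighbours of its vertex $i$. Put
\[
\Ar_L(\phi)=\sum_{i\in\phi}\frac{[o\,i\,i^+]}{L(o)L(i)L(i^+)}.
\]
This is twice the signed area of $\phi$ in the affine chart $L=1$ of the projective plane. It does not depend on the auxiliary point $o$.
\end{dfn}

Let $\kappa_i$ be the slope of the edge $i^-i$ minus the slope of the edge $ii^+$. That is,
\[
\kappa_i=\frac{[i^-\,i\,i^+]}{(a_{i^-}-a_i)(a_{i^+}-a_i)}.
\]
For any function $g$, summation by parts gives $\sum\kappa_ig(a_i)=\sum(b_{i^+}-b_i)\frac{g(a_{i^+})-g(a_i)}{a_{i^+}-a_i}$. Therefore
\begin{equation}\label{slopes}
\sum\kappa_i=\sum\kappa_ia_i=0,\qquad \sum\kappa_ia_i^2=\Ar_1(\phi),\qquad \sum\frac{\kappa_i}{a_i}=\Ar_a(\phi).
\end{equation}

\begin{thm}\label{residuethm}
Let $X_1$ and $X_2$ pass through $Z_*$ and correspond to $L_1$ and $L_2$. Then the value of $D_{12}f_N$ is
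\begin{equation}\label{residueeq}
\frac{(-1)^N}2\sum_Hw(H)\,J_H^4\sum_{\phi}\Ar_{L_1}(\phi)\Ar_{L_2}(\phi),
\end{equation}
where $H$ runs over the spherical Laman graphs on $\{3,\dots,N\}$, and $\phi$ over the faces of $H$.
\end{thm}

\begin{proof}
Call this value $R$. Start in the chart \eqref{chart}, put $v_1=su_1$ and $v_2=su_2$, and let $s\to\infty$. For $r=1,2$, the line $X_r/s$ tends to the line through $Z_*$ with $L_r(p)=u_r\cdot(p_r-p)$. These are general affine functions, and $L_r(p_r)=0$.

Use \eqref{feq} with the pairs $13$ and $24$, and multiply it by $s^2D_{12}$. Since $D_{12}f_N$ has weight $-3$ in $X_1$ and $X_2$, the left side tends to $2(-1)^NR\,L_1(3)^2L_2(4)^2$. On the right, the minors and brackets do not depend on $s$. So a diagram with $m$ edges meeting $\{1,2\}$ is of order $s^{3-m}$. We always have $m\ge3$. Equality holds exactly when $G$ consists of a graph $H$ on $\{3,\dots,N\}$ and a path $i,1,2,j$, where $i=j$ is allowed.

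For such $G$, expand along the columns of $2$, respectively $1$, and apply \eqref{pin}. This gives
\[
\Delta_G(13)=\pm[21j][1i3]J_H,\qquad \Delta_G(24)=\pm[12i][2j4]J_H.
\]
So we may assume that $H$ is Laman. The four angles at $1$ and $2$ contribute $[12i]^2[21j]^2$ to the denominator, which cancels the same factor in the numerator.

The cyclic orders on $G$ are obtained from those on $H$ by drawing the path in a face $\phi$. Inserting the edge $i1$ into an angle $(i;g,h)$ multiplies $w(H)$ by
\[
\kappa_i(1)=\frac{[igh]}{[ig1][i1h]}.
\]
If $i=j$, the two edges can be inserted in two orders. By the Pl\"ucker relation, the two factors add up to $\kappa_i(1)\kappa_i(2)$. Hence
\[
2(-1)^NR=\sum_Hw(H)J_H^4\sum_\phi S_1(\phi)S_2(\phi),\qquad S_1(\phi)=\sum_{i\in\phi}\kappa_i(1)\frac{[1i3]^2}{L_1(i)L_1(3)^2},
\]
where $S_2$ is the same expression with $2,4$ in place of $1,3$.

In homogeneous coordinates $(a,b,1)$, both $S_1(\phi)$ and $\Ar_{L_1}(\phi)$ are $SL_3$ invariant and of degree zero in each point. To compare them, we may take $L_1=1$ and move $p_1$ to $(0,1,0)$. Orient $\phi$ so that its angles are $(i;i^+,i^-)$. Then $\kappa_i(1)=-\kappa_i$ and $[1i3]=a_3-a_i$. By \eqref{slopes}, $S_1=-\Ar_{L_1}$. In the same way, $S_2=-\Ar_{L_2}$.
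\end{proof}

\begin{eg}\label{lowloops}
For $N=5$, the only $H$ is a triangle. It has two faces, $J_H=\pm[345]$, and the product of its angles is $-[345]^6$. So \eqref{residueeq} is the residue of $1/\prod_{i<j}D_{ij}$.

For $N=6$, the graph $H$ is $K_4$ minus an edge $kl$, in one of two mirror embeddings. Let $i,j$ be its other vertices. Let $(\lambda_m)$ be the affine dependence among the four points given by Cramer's rule, and put $x_m=\lambda_mL_1(m)$ and $y_m=\lambda_mL_2(m)$. One finds
\[
w(H)J_H^4=\frac1{\lambda_i\lambda_j\prod_{e\in H}D_e},\qquad
\sum_\phi\Ar_{L_1}(\phi)\Ar_{L_2}(\phi)=\frac{x_iy_j+x_jy_i+\sum_mx_my_m}{\prod_mL_1(m)L_2(m)}.
\]
The term $\sum_m x_my_m$ drops out of the total, because $\sum\lambda_k\lambda_lD_{kl}=0$. What remains is the residue of $(D_{12}D_{34}D_{56}+\cdots)/\prod_{i<j}D_{ij}$, where the numerator runs over the fifteen pairings.

A function of weight $-4$ with no poles is zero, so these residues determine $f_5$ and $f_6$. They are the known one- and two-loop functions of \cite{EHKS}.
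\end{eg}

\section{The language of canonical forms and pseudo-triangulations}\label{language}

This section fixes definitions and recalls known tools. We claim no novelty for it.

\subsection{Canonical forms}

Canonical forms were introduced in \cite{ABL} through a recursion on boundaries. The recursion was extended in \cite{DHS} to regions whose boundaries carry signs and multiplicities. Brown and Dupont \cite{BD} recast it in terms of homology classes and Hodge theory; see also \cite{KPS}. We use a birational version of their point of view, since the correlahedron has no preferred compactification.

For an irreducible complex variety $M$, let $\cH^q(M)$ be the direct limit of $H^q(U,\Q)$ over the smooth Zariski open subsets $U\neq\emptyset$. It depends only on the function field $K$ of $M$, and we also write $\cH^q(K)$. For $t\in K^*$, let $\{t\}\in\cH^1$ be the class of $\dlog t/2\pi i$.

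\begin{dfn}
A \emph{pure form} is a $\Q$-linear combination of forms $\dlog t_1\wedge\dots\wedge\dlog t_q$. Its \emph{class} is the same combination of the products $\{t_1\}\cdots\{t_q\}$. Such classes are called \emph{pure}.
\end{dfn}

Pure forms have logarithmic poles on every smooth model. By Deligne's theorem that logarithmic forms inject into cohomology \cite[3.2.13, 3.2.14]{Del}, a pure form is determined by its class. For a prime divisor $E$ on a smooth model, the Gysin sequence gives a residue map $\partial_E:\cH^q(M)\to\cH^{q-1}(E)$. If $t$ is a local equation for $E$ and $\alpha$ extends across $E$, then $\partial_E\alpha=0$ and $\partial_E(\{t\}\alpha)=\alpha|_E$. So the residue of a pure form is pure, and it corresponds to $\partial_E$.

Now let $M$ be defined over $\R$ and have dimension $d$. A \emph{region} is a $\Z$-linear combination of oriented open semialgebraic subsets of the smooth real points. After we remove a suitable hypersurface, a region $\cS$ becomes a combination of closed oriented submanifolds of a smooth complex variety. Let $\cl(\cS)\in\cH^d(M)$ be its Poincar\'e dual. The ray $\R_{>0}\subset\C^*$ is dual to $\{t\}$. We fix the overall sign so that the orthant $\R_{>0}^d$ has class $\{t_1\}\cdots\{t_d\}$.

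\begin{dfn}\label{canonicaldfn}
A \emph{canonical form} of $\cS$ is a pure form whose class is $\cl(\cS)$.
\end{dfn}

A canonical form is unique if it exists. Its periods, on a small enough Zariski open set, are $(2\pi i)^d$ times intersection numbers with $\cS$. We use four rules.
\begin{enumerate}
\item[(R1)] The class is additive. It is unaffected by sets of lower dimension and by real birational maps.
\item[(R2)] Call $\cS$ a \emph{cell} if some birational coordinates $t_1,\dots,t_d$ identify it with the orthant, up to sets of lower dimension. Its canonical form is $\pm\bigwedge\dlog t_i$, with the sign that is positive for the orientation of $\cS$.
\item[(R3)] A product region $\cS'\times\R$ has class zero, since $\R\subset\C$ bounds a half plane.
\item[(R4)] The residue $\partial_E\cl(\cS)$ is the class of the oriented boundary of $\cS$ along $E$. Here $\{t>0\}\times\cS'$ has boundary $\cS'$. The residue is zero if the real points of $E$ are not Zariski dense.
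\end{enumerate}
The last rule holds because the Gysin residue is dual to the boundary map in Borel--Moore homology. It shows that the residue of a canonical form is the canonical form of the boundary. This is the recursion of \cite{ABL,DHS}.

The next lemma lets us pass from the boundary back to the region. Its proof adapts the arguments of Milnor \cite{Mil} and of Bass and Tate \cite{BT} for Milnor $K$-groups.

\begin{lem}\label{purity}
Let $\pi:\bA^m\dashrightarrow M$ be a dominant rational map and let $\alpha\in\cH^q(M)$, with $q\ge1$. If $\partial_E\pi^*\alpha$ is pure for every prime divisor $E\subset\bA^m$, then $\alpha$ is pure.
\end{lem}

\begin{proof}
We first prove a statement in one variable. Let $K$ be a function field, and suppose that $\beta\in\cH^q(K(t))$ has pure residues at all irreducible polynomials $g\in K[t]$. We claim that
\begin{equation}\label{milnor}
\beta=\gamma+\beta_0,\qquad\text{with $\gamma$ pure and }\beta_0\in\cH^q(K).
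\end{equation}
Only finitely many residues are nonzero. The residue at $g$ is a combination of products $\{h_2\}\cdots\{h_q\}$, where the $h_r$ are polynomials of smaller degree than $g$. Subtracting the same combination of the $\{g\}\{h_2\}\cdots\{h_q\}$ removes this residue. It changes only residues at polynomials of smaller degree, and these remain pure. After finitely many steps no residue is left. By the Gysin sequence, the class then extends to $U\times\bA^1$ for a smooth model $U$ of $K$, so it comes from $U$. This proves \eqref{milnor}.

Next we show that $\beta=\pi^*\alpha$ is pure, by induction on $m$, for any class whose residues on $\bA^m$ are pure. For $m=0$ the group $\cH^q$ is zero. For $m>0$, apply \eqref{milnor} to the last coordinate. For a prime divisor $E\subset\bA^{m-1}$, the residue of $\beta_0=\beta-\gamma$ along $E\times\bA^1$ is pure. Restricting to a general value of $t$ shows that $\partial_E\beta_0$ is pure. So $\beta_0$ is pure by induction.

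Finally, restrict $\pi^*\alpha$ to a general subvariety that is generically finite and dominant over $M$. This shows that $\alpha$ becomes pure in a finite extension $K[t]/(g)$ of the function field $K$ of $M$. The class $\{g\}\alpha\in\cH^{q+1}(K(t))$ therefore satisfies the hypothesis of \eqref{milnor}. Taking residues at $t=\infty$ in \eqref{milnor} shows that $(\deg g)\,\alpha$ is pure.
\end{proof}

\subsection{Pseudo-triangulations}

A \emph{pseudo-triangle} is a simple polygon with exactly three angles smaller than $\pi$, at its \emph{corners}, and all other angles larger than $\pi$. A straight-line graph is \emph{pointed} if every vertex has an angle larger than $\pi$. A \emph{pointed pseudo-triangulation} is a pointed non-crossing graph whose outer face is bounded by a convex polygon and whose bounded faces are pseudo-triangles.

\begin{thm}[Rote, Santos and Streinu {\cite[Section 2 and Theorem 3.1]{RSS}}]\label{rss}
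Let $p$ consist of $n\ge3$ points in general position. Regard the $D_{ij}$ as linear forms on the $(2n-3)$-dimensional space of velocities modulo trivial motions. As $H$ runs over the pointed non-crossing graphs on $p$, the cones spanned by $\{D_e\}_{e\in H}$ form a simplicial fan. Its support is the cone spanned by all the $D_{ij}$. Its maximal cones are those of the pointed pseudo-triangulations of $p$, and these are Laman graphs.
\end{thm}

This fan is the normal fan of the simple polyhedron constructed in \cite{RSS}.

\begin{dfn}
Let $H$ be a spherical Laman graph with a chosen outer face $\phi_0$. A \emph{labelling} $T$ marks one angle at each vertex as \emph{big}, so that all angles of $\phi_0$ are big and every other face has exactly three angles that are not. A \emph{realization} of $(H,\phi_0,T)$ is a drawing of $H$ as a pointed pseudo-triangulation, in which the cyclic orders are counterclockwise, the outer face is $\phi_0$, and the big angles are those larger than $\pi$.
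\end{dfn}

\begin{thm}[Haas et al.\ {\cite[Section 5]{Haas}}]\label{haas}
Every labelling of a spherical Laman graph with a chosen outer face has a realization.
\end{thm}

\section{Twistor diagrams and the correlahedron}\label{geometry}

We first reduce the problem to one facet, and decompose the facet into pieces indexed by labellings. We then compute the forms of these pieces and compare their sum with Theorem \ref{residuethm}.

\subsection{The correlahedron and its facets}

In \cite{EHM}, the correlahedron of maximal degree is the set of $(2N-4)$-planes $Y\subset\R^{2N}$ with $\langle YX_iX_j\rangle>0$, where the $X_i$ are fixed $2$-planes that span $\R^{2N}$. Projecting through $Y$ gives $N$ framed lines in $\R^4$, up to $GL_4$, and $\langle YX_iX_j\rangle=D_{ij}$. The region is invariant under orientation preserving changes of the frames. We divide by this redundancy, together with its invariant measure.

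Let $\cX=Gr(2,4)^N$ and $\Gamma=PGL_4$. Let $M$ be a variety whose function field is the field of $\Gamma$-invariant rational functions on $\cX$.

\begin{dfn}
The \emph{correlahedron} $\cC_N\subset M(\R)$ is the image of the set of configurations of real lines that have frames with $D_{ij}>0$ for all $i\neq j$.
\end{dfn}

The form $d^4x=d^2p\,d^2v$ extends to a nowhere vanishing form of weight $4$ on $Gr(2,4)$. Contracting $\prod d^4x_i$ with a basis of the Lie algebra of $\Gamma$ gives a weighted top form $\mu$ on $M$. Since the weights are even, $\mu$ orients $\cC_N$. Since $f_N$ has weight $-4$, the product
\[
\Omega_N=f_N\,\mu
\]
is a rational top form on $M$. We fix the scale of the basis in \eqref{measure} below.

\begin{lem}\label{quotient}
Let $N\ge6$ and let $E\subset\cX$ be a prime divisor. There is an invariant affine open set $U\subset\cX$, defined over $\R$ and meeting $E$, such that $U\to U/\Gamma$ is a principal bundle over a smooth variety. The boundary of $\cC_N$ in $(U/\Gamma)(\R)$ lies in the divisors $D_{ij}=0$.
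\end{lem}

\begin{proof}
For a set $I$ of five vertices, let $g_I=\det(D_{ij})_{i,j\in I}$. A prime factor of $g_I$ involves only the lines in $I$. Since $N\ge6$, no prime factor divides every $g_I$. So we can choose $I$ and a pair $e_0$ such that $h=g_I\prod_{e\ne e_0}D_e$ does not vanish on $E$. The set $U=\{h\ne0\}$ is affine, because $h$ has positive weight in every line.

Identify $\Gamma$ with $SO_6/\{\pm1\}$, acting on $\bigwedge^2\C^4$. If $g\in SO_6$ fixes a point of $U$, then $gX_i=t_iX_i$, with $t_it_j=1$ for all $ij\ne e_0$. So the $t_i$ are all $1$ or all $-1$. Then $\pm g$ fixes a nondegenerate hyperplane pointwise and has determinant one, so it is the identity. Thus $\Gamma$ acts freely on $U$, and Luna's slice theorem \cite{Luna} gives the principal bundle.

A real point of $U/\Gamma$ lifts to $U(\R)$ exactly when the associated $\bP^3$-bundle has a real point above it. That bundle is smooth and proper, so this condition is open and closed. Among such points, $\cC_N$ is the set where all the products $D_{ij}D_{jk}D_{ki}$ are nonzero and have the same sign.
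\end{proof}

Let $\cB$ be the boundary of $\cC_N$ along $D_{12}=0$. It consists of the real configurations with $D_{12}=0$ and all other $D_{ij}$ positive, and the correlahedron lies on just one side of it. So $\cB$ has multiplicity one, and is oriented by $\Res(\mu/D_{12})$.

The group $\Gamma$ is transitive on pairs of distinct intersecting lines. We fix $X_1$ and $X_2$ to be the lines through $Z_*$ with $L_1=1$ and $L_2=a$. The other $n=N-2$ lines are then in the chart \eqref{chart}. The stabilizer $\Gamma_{12}$ of the pair has dimension eight. It acts on the plane through the group $\Gamma_0$ of maps
\[
(a,b)\mapsto(\alpha a,\ \beta b+\gamma a+\delta).
\]
If $A$ is the linear part of this map, it acts on velocities by $v\mapsto\rho A^{-T}v$ plus a trivial motion. Here $\alpha,\beta,\rho$ are arbitrary nonzero scalars. Therefore
\begin{equation}\label{facet}
\cB=\{(p,v):a_i>0,\ D_{ij}>0\}\big/\{g\in\Gamma_{12}(\R):\alpha>0,\ \rho>0\}.
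\end{equation}
The group in \eqref{facet} has two components, since it contains the reflection $b\mapsto-b$.

Let $\nu_p$ be the contraction of $\prod d^2p_i$ with the generators $\partial_b$, $a\partial_b$, $a\partial_a$, $b\partial_b$ of $\Gamma_0$. Let $\nu_v$ be the contraction of $\prod d^2v_i$ with the three trivial motions and the scaling of $v$. Extending a basis of the Lie algebra of $\Gamma_{12}$ to one of $\Gamma$ shows that $\Res(\mu/D_{12})$ is a constant multiple of $\nu_p\wedge\nu_v$. The size of the constant does not depend on $N$. We normalize $\mu$ so that
\begin{equation}\label{measure}
\Res(\mu/D_{12})=\nu_p\wedge\nu_v .
\end{equation}

\begin{dfn}
Let $T$ be a labelling of $(H,\phi_0)$, where $H$ has vertices $3,\dots,N$. Let $\cB(H,\phi_0,T)$ be the set of $(p,v)$ such that $p$ is a realization, all $a_i>0$, and $D_e>0$ for $e\in H$. We take it modulo the identity component of $\Gamma_{12}(\R)$, and orient it by $\nu_p\wedge\nu_v$.
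\end{dfn}

These regions are not contained in $\cB$, since only the edges of $H$ are required to expand.

\begin{prop}\label{decomposition}
We have $2\cl(\cB)=\sum_{H,\phi_0,T}\cl\big(\cB(H,\phi_0,T)\big)$.
\end{prop}

\begin{proof}
If we divide in \eqref{facet} by the identity component only, we cover $\cB$ twice. The orientations agree, because the reflection preserves $\nu_p\wedge\nu_v$.

Fix $p$ in general position. The dilation $v=p$ makes every $D_{ij}$ positive, so the support of the fan in Theorem \ref{rss} contains no line. Its indicator function is the sum of the indicator functions of the interior cones of the fan, with sign $(-1)^{\operatorname{codim}}$. Linear relations among indicator functions of closed convex cones are preserved by polar duality \cite[Theorem IV.1.5]{Bar}. So, away from the hyperplanes $D_{ij}=0$,
\begin{equation}\label{brion}
\mathbf 1\{\text{all }D_{ij}>0\}=\sum_{H'}(-1)^{2n-3-|H'|}\,\mathbf 1\{D_e>0\text{ for }e\in H'\}.
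\end{equation}
Here $H'$ runs over the graphs of the interior cones. They are nonempty, and their list depends only on the signs of the brackets of $p$.

Fix these signs, and suppose that $H'$ is not maximal. Extend it to a pointed pseudo-triangulation $H$, and choose $e_0\in H'$. For fixed $p$, the ratios $D_e/D_{e_0}$ with $e\in H\setminus e_0$ are birational coordinates on the velocities modulo trivial motions and scaling. The sign of their Jacobian depends only on $p$. At least one of them is unconstrained, so this term has class zero by (R3).

The remaining terms have sign $+1$, and correspond to the pointed pseudo-triangulations of $p$. Each of these is a realization of exactly one triple $(H,\phi_0,T)$.
\end{proof}

\subsection{The cells of a diagram}

We describe a realization by its outer polygon and the affine shapes of its faces. For a polygon $\phi$, write $\Pi(\phi)=\prod_{i\in\phi}\big|[i^-\,i\,i^+]\big|$. In this subsection every form is taken with the sign that is positive on its region. Absolute values are resolved on that region, and the result is regarded as a rational form.

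\subsubsection{Shapes of faces}

\begin{lem}\label{cut}
Let $i$ be a vertex of a polygon $\phi$, with neighbours $g$ and $h$. Replace it by the two vertices $p_i+s(p_g-p_i)$ and $p_i+t(p_h-p_i)$, where $0<s,t<1$. This change of variables is birational. It multiplies the form $\prod d^2p/\Pi(\phi)$ by $\dlog\frac s{1-s}\wedge\dlog\frac t{1-t}$.
\end{lem}

\begin{proof}
We recover $p_i$ as the intersection of two edge lines. The Jacobian is $(1-s)(1-t)\,|[gih]|$. The brackets at $g$ and $h$ are multiplied by $1-s$ and $1-t$. The bracket at $i$ is replaced by the two brackets $(1-s)t\,[gih]$ and $s(1-t)\,[gih]$. The resulting factor is $ds\,dt/\big(s(1-s)t(1-t)\big)$.
\end{proof}

\begin{lem}\label{shape}
Fix corners $A,B,C$ with $[ABC]=1$, and fix the number of vertices on each side. The pseudo-triangles $\phi$ with these data form a cell. Its canonical form is $\prod d^2p_i/\Pi(\phi)$, where the product is over the vertices that are not corners.
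\end{lem}

\begin{proof}
Such a pseudo-triangle consists of three convex chains that bend into the triangle $ABC$. The only further condition is that the two edges at each corner are in the correct order. Indeed, the two chains at that corner then lie in disjoint sectors, so they cannot cross. Cutting a vertex as in Lemma \ref{cut}, or undoing a cut, does not change the directions of the edges at the corners. So we may assume that each side has at most one vertex.

Use barycentric coordinates. Let $c=(c_A,c_B,c_C)$ be the vertex on the side $AB$. Its bracket is $c_C$. The positive ratios $c_C/c_B$ and $c_C/c_A$ describe the rays to $c$ from $A$ and from $B$. They are birational coordinates for $c$, with $\dlog$ form $d^2c/(c_Ac_Bc_C)$.

Let $b$ be the vertex on the side $CA$, and put $\xi=c_C/c_B$ and $\zeta=b_B/b_C$. The bracket at $A$ is $c_Bb_C(1-\xi\zeta)$, and the condition at $A$ is $\xi\zeta<1$. If the side $AB$ has no vertex, these formulas hold with $c=B$ and $\xi=0$, and similarly for $CA$. The set $\{\xi,\zeta>0,\ \xi\zeta<1\}$ is a cell, with form $\dlog\xi\wedge\dlog\zeta/(1-\xi\zeta)$. The three corners involve disjoint sets of ratios, and the product of their forms is the stated one.
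\end{proof}

\begin{lem}\label{hull}
Consider the strictly convex counterclockwise polygons $\phi$ with given vertex labels in the half plane $a>0$, modulo the identity component of $\Gamma_0(\R)$. This region is a sum of cells, and its canonical form is
\[
\frac{\Ar_1(\phi)\Ar_a(\phi)}{\Pi(\phi)}\,\nu_p .
\]
\end{lem}

\begin{proof}
Split the region according to its leftmost vertex $l$ and its rightmost vertex $r$, and put $\omega=a_r-a_l$. We claim that each piece is a cell with form
\begin{equation}\label{hullcell}
\frac{\kappa_l\kappa_r\,\omega^2}{a_l\,\Pi(\phi)}\,\nu_p .
\end{equation}
Cutting a vertex other than $l$ and $r$ does not change $\kappa_l$ or $\kappa_r$. So by Lemma \ref{cut}, we may assume that the upper and lower chains each have at most one vertex $u$.

Use $\partial_b$ and $a\partial_b$ to set $b_l=b_r=0$. This contributes a factor $\omega$ to $\nu_p$. The remaining conditions are $0<a_l<a_r$, that $a_l<a_u<a_r$, and that each $b_u$ has a given sign. Modulo the scalings of $a$ and $b$, they define a cell with form
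\[
\frac1{a_l\,\omega}\prod_u\frac{\omega}{(a_u-a_l)(a_r-a_u)|b_u|}\cdot\frac{\nu_p}{\omega}.
\]
The bracket at $u$ is $\omega|b_u|$. By the formula for $\kappa_l$ and $\kappa_r$, this form equals \eqref{hullcell}, whether there are one or two vertices $u$.

Finally, by \eqref{slopes}, the sum of $\kappa_l\kappa_r(a_r-a_l)^2/a_l$ over all $l$ and $r$ is $\Ar_a(\phi)\Ar_1(\phi)$.
\end{proof}

\subsubsection{Gluing the faces}

Fix $(H,\phi_0,T)$. Call a vertex \emph{interior} if it is not on $\phi_0$. For a bounded face $\phi$, let $[\phi]$ be the bracket of its three corners, in counterclockwise order. An interior vertex $i$ has its big angle in one bounded face $\phi(i)$. Write
\begin{equation}\label{tutte}
p_i=\sum_jw_{ij}\,p_j,\qquad\sum_jw_{ij}=1,
\end{equation}
where $j$ runs over the three corners of $\phi(i)$. The barycentric coordinates $w_i=(w_{ij})_j$ record exactly the affine shapes of the bounded faces. Let $W_T$ be the matrix $(w_{ij})$, restricted to interior $i$ and $j$. Solving \eqref{tutte} for $p$ is a directed version of Tutte's embedding, a method introduced for this purpose in \cite{Haas}.

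\begin{lem}\label{glue}
The map that sends $p$ to its outer polygon and the $w_i$ is birational. Up to sets of lower dimension, it identifies the realizations with the product of the set of strictly convex counterclockwise polygons and the cells of Lemma \ref{shape}. On this product $\det(1-W_T)>0$. For a fixed outer polygon,
\[
\prod_{i\text{ interior}}d^2w_i=\det(1-W_T)^2\prod_{i\text{ interior}}\frac{d^2p_i}{[\phi(i)]}.
\]
\end{lem}

\begin{proof}
By Theorem \ref{haas}, a realization exists. In it, each interior vertex lies strictly inside the triangle of corners of $\phi(i)$. Following a general linear function upwards, we reach $\phi_0$ from any vertex by steps $i\to j$ with $w_{ij}>0$. These steps are available for every choice of shapes. So $W_T$ is nonnegative with spectral radius less than one, and $\det(1-W_T)>0$. The inverse map is given by solving \eqref{tutte}. Differentiating \eqref{tutte} gives the Jacobian.

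It remains to show that for a general convex polygon and general shapes, the solution of \eqref{tutte} is a realization. Each $[\phi]$ is a rational function of these data, and it is nonzero at a realization. So for general data every face is an invertible affine image of its shape. It is thus a pseudo-triangle with the correct corners, although it might be reflected.

The interior angles of all these pseudo-triangles have the same total as in a realization. If $\phi_0$ has $m$ vertices, this total is $2\pi(n-m)+(m-2)\pi$. At an interior vertex with big angle $\theta>\pi$, the other angles form a chain joining the two edges of the big angle. So they add up to at least $2\pi-\theta$. At a vertex of $\phi_0$, the angles of the bounded faces add up to at least the angle of the outer polygon. These lower bounds already have the correct total, so each is an equality.

It follows that the angles at each vertex all turn in the same direction, and cover the full angle there exactly once. So all faces have the same orientation, which is the positive one along $\phi_0$. Together they define a map from a disc to the plane that is locally injective and is a homeomorphism on the boundary. Such a map is an embedding.
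\end{proof}

\subsubsection{The fourth power of the rigidity determinant}

The next lemma is a determinantal form of the Maxwell--Cremona correspondence between stresses and liftings. It is what makes the cells add up.

\begin{lem}\label{determinant}
Fix $(H,\phi_0)$ and a sign for $J_H$. There are signs $\epsilon_T$ such that the polynomials $\tau_T=\epsilon_T\prod_{\phi\neq\phi_0}[\phi]$ satisfy
\[
J_H=\sum_T\tau_T,\qquad\text{and}\qquad J_H=\tau_T\det(1-W_T)\ \text{ for each labelling }T.
\]
\end{lem}

\begin{proof}
Let $\Aff$ be the three dimensional space of affine functions on the plane. Let $V$, $V^\circ$, $E$ and $F$ be the sets of vertices, interior vertices, edges and bounded faces. Let $\Theta$ be the set of angles in bounded faces. Consider the map
\[
\Aff^F\oplus\,\R^{V^\circ}\to\R^\Theta,
\]
whose component at the angle of $\phi$ at $i$ is $\psi_\phi(p_i)-h_i$, with $h_i=0$ for $i\notin V^\circ$. If $\phi_0$ has $m$ vertices, both sides have dimension $4n-6-m$. Let $\Lambda$ be the determinant.

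Expand $\Lambda$ along the columns $h_i$. Each interior vertex selects one of its angles, and the remaining matrix has one block of three columns for each face. Its determinant vanishes unless every face keeps exactly three angles. So the nonzero terms correspond to the labellings, and the term of $T$ is $\tau_T=\pm\prod[\phi]$.

Next fix $T$, and use the rows of the angles that are not big to eliminate the $\psi_\phi$. The row of the big angle at $i$ becomes $\sum_jw_{ij}h_j-h_i$. The term of $T$ corresponds to the entries $-h_i$. Hence $\Lambda=\tau_T\det(1-W_T)$.

It remains to prove that $\Lambda=\pm J_H$. We use the multiplicativity of the determinant of an exact complex \cite[Appendix A]{GKZ}. The augmented cellular chain complex of the disc,
\[
0\to\Aff^F\to\Aff^E\to\Aff^V\to\Aff\to0,
\]
comes from an exact complex over $\Z$, so its determinant is $\pm1$.

Consider the following subcomplex. On faces it is zero. On the edge $ij$ it is spanned by the function $[ij\,\cdot\,]$. On the vertex $i$ it consists of the functions $\det(u,\,\cdot-p_i)$ with $u\in\R^2$. It includes the last term $\Aff$. Its first map sends $ij$ to the vectors $\pm(p_j-p_i)$ at $i$ and $j$, and its second map pairs the vectors $u$ with the three trivial motions. So it is the transpose of the complex that defines $J_H$, and its determinant is $\pm J_H$.

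Evaluation at the points $p_i$ identifies the quotient complex with
\[
0\to\Aff^F\to\R^{\text{half-edges}}\to\R^V\to0 .
\]
The volume forms are compatible, because
\[
\det\big([ij\,\cdot\,],\psi,\psi'\big)=\psi(p_i)\psi'(p_j)-\psi(p_j)\psi'(p_i),
\]
and similarly at a vertex. The first map of the quotient factors through $\R^\Theta$. The sequence
\[
0\to\R^{V^\circ}\to\R^\Theta\to\R^{\text{half-edges}}\to\R^V\to0
\]
is exact over $\Z$. Indeed, it is a direct sum over the vertices, whose links are cycles or paths. So the quotient is given by the map with determinant $\pm\Lambda$.

This map starts in degree two, while the first map of the subcomplex starts in degree one. They therefore enter the total determinant with opposite exponents, and $\Lambda/J_H=\pm1$.
\end{proof}

\begin{eg}
Let $H$ be the triangular prism, with outer face $ABC$ and inner triangle $A'B'C'$. There are two labellings, according to the direction in which the inner triangle is twisted. Lemma \ref{determinant} reads
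\[
\pm J_H=[A'B'C']\big([ABB'][BCC'][CAA']-[ABA'][BCB'][CAC']\big).
\]
The rigidity determinant has opposite signs on the realizations of the two labellings.
\end{eg}

\begin{thm}\label{diagramthm}
Let $H$ be a spherical Laman graph on $\{3,\dots,N\}$ and let $\phi_0$ be a face. The region $\sum_T\cB(H,\phi_0,T)$ is a sum of cells, and its canonical form is
\[
(-1)^N\,w(H)\,J_H^4\,\Ar_1(\phi_0)\Ar_a(\phi_0)\ \nu_p\wedge\nu_v .
\]
\end{thm}

\begin{proof}
Fix $T$. By Lemmas \ref{shape}, \ref{hull} and \ref{glue}, the realizations in $a>0$, modulo the identity component of $\Gamma_0(\R)$, form a sum of cells. Let $\phi$ be a bounded face with $m$ vertices. Rescaling its brackets to barycentric coordinates gives a factor $[\phi]^m$, and the Jacobian of Lemma \ref{glue} gives $[\phi]^{3-m}$. So the canonical form of this set of realizations is
\[
\frac{\Ar_1(\phi_0)\Ar_a(\phi_0)}{\Pi(\phi_0)}\,\det(1-W_T)^2\prod_{\phi\ne\phi_0}\frac{[\phi]^3}{\Pi(\phi)}\ \nu_p .
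\]
On every realization, $|J_H|=\epsilon_TJ_H$ is nonzero, by Lemmas \ref{glue} and \ref{determinant}. So the ratios of the $D_e$ with $e\in H$ identify the allowed velocities with an orthant. Its form is $\epsilon_TJ_H\,\nu_v/\prod_{e\in H}D_e$.

Now multiply these two forms. Each vertex has exactly one angle larger than $\pi$. Hence $\prod_\phi\Pi(\phi)$, taken over all faces, is $(-1)^n=(-1)^N$ times the product of the brackets of all angles. By Lemma \ref{determinant},
\[
\det(1-W_T)^2\prod_{\phi\ne\phi_0}[\phi]^3\cdot\epsilon_TJ_H=J_H^3\,\tau_T .
\]
So the canonical form of $\cB(H,\phi_0,T)$ is
\[
(-1)^Nw(H)\,J_H^3\,\tau_T\,\Ar_1(\phi_0)\Ar_a(\phi_0)\,\nu_p\wedge\nu_v .
\]
Summing over $T$ and using $\sum_T\tau_T=J_H$ gives the result.
\end{proof}

\subsection{The canonical form of the correlahedron}

The geometry and the Feynman rules have now produced the same sum.

\begin{thm}\label{facetthm}
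The facet $\cB$ has a canonical form, and it is the residue of $\Omega_N$ along $D_{12}=0$.
\end{thm}

\begin{proof}
By Proposition \ref{decomposition} and Theorem \ref{diagramthm}, the canonical form of $\cB$ is
\[
\frac{(-1)^N}2\sum_Hw(H)J_H^4\sum_{\phi_0}\Ar_1(\phi_0)\Ar_a(\phi_0)\ \nu_p\wedge\nu_v .
\]
By Theorem \ref{residuethm} with $L_1=1$ and $L_2=a$, and by \eqref{measure}, this is the residue of $f_N\mu$.
\end{proof}

\begin{thm}\label{mainthm}
For every $N\ge5$, the correlahedron $\cC_N$ has a canonical form, and it is $\Omega_N=f_N\mu$.
\end{thm}

\begin{proof}
Suppose first that $N\ge6$. Let $\pi:\cX\dashrightarrow M$ be the quotient map and let $E\subset\cX$ be a prime divisor. Choose $U$ as in Lemma \ref{quotient}. If $E$ is not invariant, then it dominates $M$, and $\partial_E\pi^*\cl(\cC_N)=0$. If $E$ is invariant, then this residue is the pullback of the residue of $\cl(\cC_N)$ along the divisor $(E\cap U)/\Gamma$. By (R4) and Lemma \ref{quotient}, that residue is zero unless $E$ is one of the divisors $D_{ij}=0$.

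Permuting the lines preserves $\cC_N$ and $\mu$. By Theorem \ref{symmetric}, it also preserves $f_N$. So Theorem \ref{facetthm} applies to every divisor $D_{ij}=0$, and all the residues are pure. The chart \eqref{chart} is an affine space, so Lemma \ref{purity} shows that $\cl(\cC_N)$ is the class of a pure form $\omega$.

On each $U/\Gamma$, both $\omega$ and $\Omega_N$ have at most simple poles. They have the same residue along every divisor, by Theorems \ref{symmetric} and \ref{facetthm}. Write $\omega-\Omega_N=h\mu$. The form $\mu$ vanishes nowhere on $U/\Gamma$, so $h$ has no pole along any divisor of $\cX$. But $h$ has weight $-4$ in each line, so $h=0$.

For $N=5$ we argue directly. Here we may take $M$ to be the five dimensional torus of the $D_{ij}$ modulo rescaling of the lines. Let $\omega$ be the canonical form of its positive orthant. The stabilizer is trivial wherever the five Pl\"ucker vectors are independent and at most one $D_{ij}$ vanishes. This holds in codimension one. So $\omega/\mu$ is a function of weight $-4$, whose only poles are simple ones along the $D_{ij}$. It is therefore a multiple of $f_5=1/\prod D_{ij}$, and Theorem \ref{facetthm} gives $\omega=\pm\Omega_5$.

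A nonsingular matrix $(D_{ij})$ in the orthant has signature $(3,2)$, $(2,3)$ or $(1,4)$. It comes from real lines exactly in the first two cases. In the third case, scale so that $D_{i5}=1$. The other $D_{ij}$ are then the squared edge lengths of a Euclidean tetrahedron, so this set consists of the positive definite $3\times3$ matrices up to scale. The factorization $LDL^T$ identifies it with $\R_{>0}^2\times\R^3$, which has class zero by (R3). Hence $\cC_5$ has the same class as the orthant.
\end{proof}

\begin{cor}\label{residuecor}
For every $N\ge5$, the form $\Omega_N$ is a $\Q$-linear combination of wedge products of $\dlog$ forms. Take any sequence of residues, each along a prime divisor on any smooth model of the previous one. The result is the canonical form of the corresponding iterated boundary of $\cC_N$. In particular, every leading singularity of $\Omega_N$ is an integer, namely the signed number of corners of the correlahedron at that flag.
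\end{cor}

\begin{proof}
Apply (R4) repeatedly to Theorem \ref{mainthm}. A region in a point is an integer.
\end{proof}

\begin{rmk}
One such sequence of residues sets $D_{12}=D_{23}=\dots=D_{m1}=0$. In \cite[Section 5]{EHM}, this boundary is identified with the squared amplituhedron of maximal degree, with $m$ legs and $N-m$ loops. The corresponding limit of $f_N$ is identified with the squared amplitude \cite{ABMS,EHM}. Corollary \ref{residuecor} shows that the limit of the form is the canonical form of the limit of the geometry, for all $m$ and $N$.
\end{rmk}

\begin{rmk}\label{degreezero}
Some restriction on the Grassmann degree is needed in the conjecture of \cite{EHM}. In their notation, a volume form gives a potential $\mathcal G$ that is invariant under the supersymmetries $\theta^I_{i\alpha}\mapsto\theta^I_{i\alpha}+\epsilon^I_AZ^A_{i\alpha}$. The correlator is $\prod_iD_i^4\,\mathcal G$. Choose the polarizations $y_i=X_i$. Then $D_i^4$ is the product of the four anticommuting derivations $\sum_IZ^I_{i\beta}\,\partial/\partial\theta^I_{i\alpha}$. The sum of those with $\alpha=\beta$, over all $i$, is a supersymmetry. So $\prod_iD_i^4\,\mathcal G=0$ for these polarizations.

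In degree $k=0$, however, the connected planar correlator is the sum of $\prod y_{ij}^2/x_{ij}^2$ over all $N$-cycles. This is a nonzero constant when $y_i=X_i$. So no volume form produces the correlator of degree zero.
\end{rmk}

\section{Future work}\label{future}

Several questions remain open.

\begin{enumerate}
\item For $0<k<N-4$, the correlahedron of \cite{EHM} is a linear slice of the space studied here, and it depends on the external data. One needs a notion of positivity for these data before the conjecture has a precise meaning. Theorem \ref{rss} suggests asking for slices that meet a fixed set of faces of the cone of expansive motions.
\item Lemma \ref{purity} shows that $\Omega_N$ is a sum of $\dlog$ forms, but we have explicit cells only on the facets. A symmetric $\dlog$ formula for $\Omega_N$ itself would be useful.
\item In \cite{HHK1,HHK2}, the region is restricted and divided into chambers over the first four points. We have not compared these chambers with our cells.
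\item In computations, $f_N$ is expanded in products of the $D_{ij}$ indexed by planar graphs \cite{BHST}. Formula \eqref{residueeq} determines $f_N$, and one may hope to read the coefficients of that expansion from it.
\item The integrands of amplitudes are conjectured to be positive on the amplituhedron \cite{AHT}. The analogous question is whether $f_N>0$ on $\cC_N$. The terms of \eqref{residueeq} have both signs, so our formula does not decide this.
\end{enumerate}

\end{document}
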